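\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\GQD}{\mathrm{GQD}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ds}{\Delta_\sigma}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Four-Point Connectivities of Non-Simple Conformal Loop Ensembles}
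\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conformal loop ensemble $\CLE_{\kappa'}$ with $\kappa'\in(4,8)$ describes the clusters of the critical $q$-state Potts model for $q\in(0,4)$. We compute all of its four-point connectivities on the sphere, including the one for four points in a single cluster. The answer is a sum over isotopy classes of curves of conformal bootstrap integrals, built from the imaginary DOZZ formula, Virasoro conformal blocks and an elementary trigonometric factor. We prove it in the form of absolutely convergent series for a determining family of moments. The main geometric input is a McShane-type decomposition of a non-simple cluster, which we obtain from the coupling of the SLE loop measure with Liouville quantum gravity.
\end{abstract}

\section{Introduction}

The interfaces of the critical random-cluster model with cluster weight $q\in(0,4)$ are described by the conformal loop ensemble $\CLE_{\kappa'}$, where $q=4\cos^2(4\pi/\kappa')$ and $\kappa'\in(4,8)$. For $1\le q\le4$ on the square lattice, the convergence is the subject of the recent preprint \cite{OAI}. The basic observables of the model are its connectivities, which record how given points are distributed among clusters. The two-point connectivity is fixed by scaling. Delfino and Viti \cite{DV} predicted the three-point connectivity, and Ang, Cai, Sun and Wu \cite{ACSW2} proved their formula. That proof builds on \cite{ACSW1}, where the same authors studied the SLE loop measure through Liouville quantum gravity (LQG).

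The four-point connectivities are the first to depend on a modulus. In physics they have been studied by the conformal bootstrap; see \cite{PRS,JS,HJS,FC}. In mathematics, Cai \cite{Cai} computed the connectivities of four boundary points, and $q=4$ is treated in \cite{Q4}. A bootstrap for CLE is developed in \cite{CB}, with a realization of $c\le1$ Liouville theory that \cite{FC} describes for the dilute model. Jin, Sun and Wu \cite{JSW} derived disk two-point functions from the Virasoro representation of Baverez and Jego \cite{BJ}. They point out three obstacles to that approach: it is limited to simple loops, it needs a loop that separates the points, and its spectral expansion is not known to converge.

For four points in one Potts cluster all three obstacles are present. In this paper we get past them and determine the four-point connectivities for every $q\in(0,4)$. We know of no earlier rigorous solution for general $q$, and we use no result from \cite{CB,FC,JSW}.

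\subsection{The connectivities}

Throughout the paper $\kappa'\in(4,8)$, and
\[
\theta=\tfrac4{\kappa'},\quad b=\sqrt\theta,\quad \gamma=2b,\quad \kappa=\gamma^2,\quad Q=b+\tfrac1b,\quad n=-2\cos\pi\theta,\quad q=n^2,\quad c=1-6(\tfrac1b-b)^2 .
\]
We parametrize a conformal weight $\Delta$ by $P$ or by $\nu$, where
\[
\Delta=P^2-P_*^2,\qquad P_*=\tfrac12(\tfrac1b-b),\qquad \nu=2bP.
\]
The spin weight $\Ds\in(0,\frac1{12})$ corresponds to $P_\sigma=\frac1{4b}$, that is, to $\nu=\frac12$.

Consider a nested $\CLE_{\kappa'}$ on the sphere. Each loop has two sides. The \emph{gasket} on one side of a loop is the closure of the set of points on that side which no further loop separates from it. Gaskets and loops are the vertices and edges of a tree, whose two parity classes are the primal and dual clusters. Each gasket $\cK$ carries the conformally covariant measure $\mu_\cK$ of dimension $2-2\Ds$ constructed in \cite{MS}. For a constant $A$,
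\[
\E\sum_\cK\mu_\cK(dz_1)\mu_\cK(dz_2)=A|z_1-z_2|^{-4\Ds}d^2z_1d^2z_2 .
\]
We keep one parity class, chosen by a fair coin, and normalize its two-point connectivity to $|z_1-z_2|^{-4\Ds}$. Thus $P_{aaaa}$ and $P_{aabb}$ are the densities of
\[
\frac2{A^2}\,\E\sum_\cK\mu_\cK^{\otimes4}
\qquad\text{and}\qquad
\frac2{A^2}\,\E\sum_{\substack{\cK\ne\cK'\\ \text{same parity}}}\mu_\cK^{\otimes2}\otimes\mu_{\cK'}^{\otimes2}.
\]
By M\"obius covariance it suffices to evaluate them at $(0,z,1,\infty)$, using the coordinate $1/z$ at $\infty$. Permuting the points in $P_{aabb}$ gives the other two connectivities, $P_{abab}$ and $P_{abba}$.

\subsection{The exact formula}

Let $\Gamma_b$ be the double Gamma function. The square of the imaginary DOZZ constant with weights $(\Ds,\Ds,\Delta)$ is $\mathcal C(P)^2=\mathsf c(P)/\mathsf c(P_*)$, where
\[
\mathsf c(P)=\frac{\prod_\pm\Gamma_b(b\pm2P)\,\Gamma_b(b^{-1}\pm2P)}{\prod_{\pm,\pm,\pm}\Gamma_b(\frac Q2\pm P_\sigma\pm P_\sigma\pm P)^2}.
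\]
Let $\mathcal F_\Delta(z)=1+\frac\Delta2z+\cdots$ be the Virasoro four-point block with central charge $c$, external weights $\Ds$ and internal weight $\Delta$, viewed as a formal power series. Let $\lambda(\fq)=16\fq-128\fq^2+\cdots$ be the modular lambda function on the unit disk $\D$, and let $\fq(z)$ be its inverse near $0$. Set
\begin{equation}\label{eq:w}
w_0(P)=\tan(2\pi bP)-\tan(\pi P/b),\qquad
w_1(P)=\frac{q\,\tan(2\pi bP)}{4\cos^2(2\pi bP)-q}.
\end{equation}
For integers $j,a\ge0$, let $\Delta_j=2\Ds-\frac13-j$. The corresponding momentum $P_j$ is purely imaginary. Let
\begin{equation}\label{eq:H}
H_{j,a}=\text{the coefficient of $z^j$ in }(1-z)^{-2/3}\,\fq(z)^a\,\mathcal F_{\Delta_j}(z).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\kappa'\in(4,8)$. For $i=0,1$ there is a unique finite measure $\sM_i$ on $\D$ such that, for all integers $a,a'\ge0$,
\begin{equation}\label{eq:main}
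\int_\D\fq^a\bar\fq^{a'}\,\sM_i(d\fq)=2\pi^2b\sum_{j\ge0}\frac{w_i(P_j)}{P_j}\,\mathcal C(P_j)^2\,H_{j,a}H_{j,a'} .
\end{equation}
These series converge absolutely. The image of $\sM_i$ under $\lambda$ has the form $g_i(z)|z(1-z)|^{-4/3}d^2z$, and for almost every $z$,
\[
P_{aaaa}(z)=g_0(z)+g_0(1-z)+|z|^{-4\Ds}g_0(1/z),\qquad P_{aabb}(z)=g_1(z).
\]
\end{theorem}

The points $\fq\in\lambda^{-1}(z)$ label the isotopy classes of simple curves that separate $\{0,z\}$ from $\{1,\infty\}$. Formula \eqref{eq:main} is the result of taking moments term by term in the bootstrap formula
\begin{equation}\label{eq:formal}
g_i(z)=\sum_{\fq\in\lambda^{-1}(z)}\int_{\Delta_0+\mathrm i\mathbb R}\frac{d\Delta}{2\pi \mathrm i}\;\frac{2\pi b\,w_i(P)}{P}\,\mathcal C(P)^2\,|z|^{2\Delta-4\Ds}\mathcal F_\Delta(z)\mathcal F_\Delta(\bar z),
\end{equation}
where the blocks are continued to the sheet $\fq$. We prove \eqref{eq:formal} in this sense only. The moments determine the connectivities completely, and they do not require convergence of the blocks.

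Two formal residue computations serve as checks. The pole of $w_1$ at $\Delta=0$ gives $P_{aabb}\sim|z|^{-4\Ds}$ as $z\to0$. The pole of $w_0$ at $\Delta=\Ds$ gives $P_{aaaa}\sim2\,\mathcal C(P_\sigma)^2|z|^{-2\Ds}$, and $\sqrt2\,\mathcal C(P_\sigma)$ is the constant of Delfino and Viti.

\subsection{A McShane-type decomposition via LQG}

Suppose four points lie in one gasket. Start from a small loop around the fourth point, and reveal the loops touching the explored region one after another. At some moment the unexplored region pinches into two pieces, one with two of the remaining points and one with the third. Sorting by this event writes $P_{aaaa}$ as a sum of positive terms, one for each isotopy class. The model for this step is the identity of McShane \cite{McS} and Mirzakhani \cite{Mir}.

The two pieces are not domains: each has infinitely many components. Our main geometric observation is that each piece sits in a simply connected domain exactly as an $\SLE_{\kappa'}$ loop sits inside its outer boundary. This follows from the welding behind the loop duality of \cite{ACSW1}. We show that the law of this domain satisfies Virasoro Ward identities. A positivity argument then turns these identities into a convergent expansion. Finally, we compute the structure constant of the pinch from the growth-fragmentation of \cite{MSW}, which produces $w_0$.

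\subsection{Outlook and perspectives}

\begin{enumerate}
\item Uniform bounds on blocks with $c\le1$ should make \eqref{eq:formal} a pointwise identity. Moving the contour and summing over $\fq$ should then produce the spectrum predicted in \cite{JS}. We prove neither statement.
\item The decomposition applies to any number of points. We expect that iterating it gives all $N$-point connectivities as sums over pants decompositions.
\end{enumerate}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects the results we cite. Section~\ref{sec:ward} proves the bootstrap expansion for a general measure satisfying Ward identities. Section~\ref{sec:cut} treats the geometry of the pinch, and Section~\ref{sec:const} computes its structure constant. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Backgrounds on CLE coupled with LQG}\label{sec:prelim}

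\subsection{The loop intensity measure}

Each side of a loop is a union of complementary components. These are Jordan domains, and we call them \emph{bubbles}. For a union of bubbles $X$, we write $\CR(X,z)^s$ for the $s$th power of the conformal radius of the bubble containing $z$. It is $0$ if there is no such bubble.

Let $\sL$ be the intensity measure of the loops of $\CLE_{\kappa'}$ on $\hat\C$. It is a multiple of Zhan's $\SLE_{\kappa'}$ loop measure, and given the chosen loop, its bubbles contain independent CLEs \cite[Theorem 1.1, Section 7.2]{ACSW1}. The gasket measure $\mu_X$ of a side $X$ is the sum of those of its bubbles. It gives no mass to loops, and we normalize it so that $\E[\mu_X(dz)\mid X]=\CR(X,z)^{-2\Ds}d^2z$ \cite{MS}. By \cite{SSW}, the outermost loop around $0$ of a CLE in $\D$ satisfies
\begin{equation}\label{eq:U}
U(\Delta):=\E[\CR^{-2\Delta}]=\frac n{2\cos\pi\nu},\qquad\Delta<\Ds .
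\end{equation}

Under $\sL$, let $O$ be the bubble containing $\infty$, let $\rho_\infty=\CR(O,\infty)$, and let $X$ be the side opposite to $O$. We use two measures on domains containing $0$:
\begin{itemize}
\item $\sL^\out$ is the law of $\hat\C\setminus\overline O$, restricted to the event that it contains $0$;
\item $\sL^\inn$ is the law of the bubble of $X$ containing $0$, restricted to $\{0\in X\}$.
\end{itemize}
In both cases we also keep the variable $\rho_\infty$. By loop duality \cite[Theorem 1.2]{ACSW1}, $\partial O$ is an $\SLE_\kappa$ loop. Write $\rho$ for the conformal radius at $0$. For $\bullet\in\{\inn,\out\}$, scale invariance gives $\sL^\bullet=d\log\rho\otimes\sL^{\bullet,\#}$ with $\sL^{\bullet,\#}$ a finite measure on $\{\rho=1\}$. Put $R^\bullet(\Delta)=\sL^{\bullet,\#}[\rho_\infty^{-2\Delta}]$ for $\Delta\le0$. By \cite[Theorem 1.3, Proposition 9.1]{ACSW1},
\begin{equation}\label{eq:R}
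R^\inn(\Delta)=\frac{(1-\theta)\cot(\pi(1-\theta))}{\pi\theta}\cdot\frac{\sin(2\pi P_*/b)}{P_*}\cdot\frac P{\sin(2\pi P/b)} .
\end{equation}
Finally, let $T(\Delta)$ be the density of $\sL[\rho_\infty^{-2\Delta}\mu_X^{\otimes2}]$ at $(0,1)$. Exactly one loop of a gasket surrounds $\infty$, so $T(0)=A$.

\subsection{Generalized quantum disks and marked points}\label{sec:marks}

We use the notation of \cite[Section 2]{ACSW1} for $\gamma$-LQG surfaces, with field $\phi$. In particular $\mathcal M_2^{\rm f.l.}(t,\ell)$ is the forested line with quantum length $t$ and generalized length $\ell$, and $\mathcal M^{\rm f.d.}_2(W)$ is the forested disk of weight $W$. A forested line is a Poisson process of samples from $\GQD_{0,1}$. The two-pointed generalized disk $\GQD_{0,2}=\mathcal M^{\rm f.d.}_2(\gamma^2-2)$ is a Poisson chain of \emph{beads} with law $\mathcal M^{\rm f.d.}_2(2)$.

Let $F\ge0$ be a functional of a rooted generalized disk of length $\ell$ carrying an independent CLE. Its \emph{weight} is the function $\ell\mapsto\ell^{-1-\theta}\E[e^{-\mathsf m\cdot\mathrm{Area}}F]$, where $\mathsf m=4^{1-\theta}\sin\pi\theta$.

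For $\nu$ near $\frac12$, put $\alpha=Q-\nu/b<2$. A \emph{$\nu$-mark} in $X$ is a point sampled from the chaos measure $\CR(X,z)^{-2\Delta}e^{\alpha\phi}d^2z$. A \emph{$\sigma$-mark} is a point sampled from $e^{\alpha_\sigma\phi}\mu_X$, where $\alpha_\sigma=Q-\frac1{2b}$. Both measures are intrinsic to the decorated surface. By \cite{HL} and \cite[Sections 2.4 and 8.4]{ACSW1}, the weight of $1$ is a multiple of $W(\ell)=K_\theta(\ell)/\ell$, and the weight of a $\nu$-mark is $c_\nu K_\nu(\ell)$. Here $K_\nu$ is the modified Bessel function and
\begin{equation}\label{eq:cnu}
c_\nu=\mathrm{const}\cdot\Big(\frac{\pi\mathsf m\,\Gamma(\theta)}{\Gamma(1-\theta)}\Big)^{\nu/2\theta}\frac{\Gamma(1-\nu/\theta)}{\Gamma(\nu)} .
\end{equation}
Averaging over the CLE shows that a $\sigma$-mark has weight $c_{1/2}K_{1/2}$.

We will use the following double counting, which is the method of \cite{ACSW2}. Take a quantum sphere with an independent sample from $\sL$, weight it by $e^{-\mathsf m\cdot\mathrm{Area}}$, and add marks on the two sides of the loop.
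\begin{itemize}
\item[(a)] By the welding theorem \cite[Theorem 3.3]{ACSW1}, the total mass is $\mathrm{const}\int_0^\infty f_1(\ell)f_2(\ell)\,d\ell/\ell$, where $f_1,f_2$ are the weights of the two sides.
\item[(b)] The uniformly embedded quantum sphere is the Liouville field \cite[Section 2.2]{ACSW1}. Hence the law of the loops and the marks, modulo M\"obius maps, is their law without the field multiplied by a constant and by the Liouville correlation function of the marks. For three marks this is the DOZZ constant $C^{\rm DOZZ}$ \cite{KRV}.
\end{itemize}

\subsection{The boundary exploration}\label{sec:explore}

We use the exploration of \cite{MSW} with $p=1$. Starting at the root of a generalized disk, a tip moves along the boundary and reveals each loop that it meets. The outer side of that loop becomes part of the boundary, behind the tip. When the tip reaches a cut point, the unexplored surface splits in two. We call this a \emph{pinch}. Both parts are rooted at the cut point and explored in the same way. The unexplored surfaces that occur are called \emph{pieces}. Apart from its clock, the exploration depends only on the loops and the root.

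By \cite[Theorem 5.1, Remark 5.2]{MSW} (see also \cite[Section 4.3]{ACSW1}), the lengths form a pure jump branching process. Write $W_0(\ell)=\ell^{-1-\theta}$. A piece of length $\ell$
\begin{itemize}
\item pinches into lengths $y$ and $\ell-y$, with $y<\ell/2$, at rate $W_0(y)W_0(\ell-y)W_0(\ell)^{-1}dy$;
\item reveals a loop of length $y$ and grows to $\ell+y$ at rate $\frac n2W_0(y)W_0(\ell+y)W_0(\ell)^{-1}dy$.
\end{itemize}
Given their lengths, the pieces and the interiors of the revealed loops are independent generalized disks with independent CLEs. Length and area tend to $0$ along every branch.

The successive bubbles containing a point are complementary components of the radial $\SLE_{\kappa'}(\kappa'-6)$ aimed at that point in the exploration tree of \cite{She}. They occur at times when the driving function meets the force point.

\begin{lemma}\label{lem:sep}
Almost surely, any two distinct points of the gasket that lie on no loop are separated by a pinch.
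\end{lemma}
\begin{proof}
Suppose they stay together along a branch. The bubbles containing the first point have areas tending to $0$. Their diameters then tend to $0$, by the continuity of space-filling SLE \cite{IG4}. So at some time a cut point of the piece lies between the two points. The part beyond this cut point, as seen from the tip, is untouched for as long as the points stay together. This bounds the length from below, a contradiction.
\end{proof}

\section{Conformal bootstrap from Ward identities}\label{sec:ward}

In this section we prove Proposition~\ref{prop:boot}, which expands a four-point function glued along the boundary of a random domain. Obtaining blocks from Ward identities on a loop is the approach of \cite{BJ,JSW}. What we add is that the diagonal moments have nonnegative terms, so that Tonelli's theorem gives convergence.

\subsection{Ward measures}

For a simply connected domain $0\in D\subsetneq\C$, let $f(w)=\rho(w+a_2w^2+\cdots)$ map $\D$ onto $D$. Consider the span of the functions $\rho^s\times(\text{monomial in }a_k,\bar a_k)$. Each of them is $O(\rho^s)$.

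By \cite{BJ}, this space carries two commuting Virasoro representations $L_k,\bar L_k$ of central charge $c$. The operator $L_k$ is the Lie derivative along the motion of $\partial D$ by $-z^{k+1}\partial_z$, plus a Schwarzian term when $k\le-2$. For $k\ge0$ it acts by post-composition of $f$. The function $\rho^{-2\Delta}$ is primary of weight $(\Delta,\Delta)$. Its descendants of level $(N,\bar N)$ equal $\rho^{-2\Delta-N-\bar N}$ times polynomials of bidegree at most $(N,\bar N)$, where $a_k$ has degree $k-1$.

Let $\cV$ be the sum of the weight spaces with weights $(\Delta_i,\Delta_{i'})$, $i,i'\ge0$. Since $P_j$ is imaginary, $\Delta_j$ is not a Kac weight. So the Verma modules of weights $\Delta_j$ are irreducible and inequivalent. Counting dimensions degree by degree gives
\[
\cV=\bigoplus_{j\ge0}\cV_j,
\]
where $\cV_j$ consists of the descendants of $\rho^{-2\Delta_j}$ in $\cV$. For $F$ of weight $(\Delta_j,\Delta_j)$, let $\pi_j(F)$ be the coefficient of $\rho^{-2\Delta_j}$ in this decomposition. By irreducibility,
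\begin{equation}\label{eq:irr}
\text{the $\cV_j$-component of $F\in\cV$ is determined by the numbers }\pi_j(LF),
\end{equation}
where $L$ ranges over the monomials in $L_k,\bar L_k$, $k\ge1$, that bring $F$ to weight $(\Delta_j,\Delta_j)$.

\begin{definition}
Let $m$ be a measure on simply connected domains that contain $0$ and omit $1$ and $\infty$, with $m(\rho^s)<\infty$ for $s>0$. It is a \emph{Ward measure} with weight $\Delta'$ at $\infty$ if
\[
m(L_{-k}F)=(h+k\Ds-\Delta')\,m(F),\qquad m(\bar L_{-k}F)=(\bar h+k\Ds-\Delta')\,m(F)
\]
for $k\ge1$ and $F$ of weight $(h,\bar h)$, whenever the functions involved lie in $\cV$.
\end{definition}

Ward measures come from conformal restriction. Let $m_{\mathbf z}$ be measures on Jordan domains $D\ni0$, indexed by points $z_i\notin D$ that carry weights $\delta_i$. For a Jordan domain $V\not\ni0$ put
\[
m^V_{\mathbf z}(dD)=1_{\{\hat\C\setminus D\subset V\}}\,e^{\frac c2\Lambda^*(\partial D,\hat\C\setminus V)}\,m_{\mathbf z}(dD),
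\]
where $\Lambda^*$ is the normalized Brownian loop mass. We call the family \emph{covariant} if
\begin{equation}\label{eq:cov}
\Phi_*m_{\mathbf z}^V=\prod_i|\Phi'(z_i)|^{2\delta_i}\,m_{\Phi(\mathbf z)}^{\Phi(V)}
\end{equation}
for conformal maps $\Phi$ between such domains. Here $\Phi$ acts on $\hat\C\setminus D$.

Zhan's restriction theorem \cite[Theorem 5.1]{Zhan} holds for both simple and non-simple loops. It shows that $\rho_\infty^{-2\Delta}\sL^\inn$ and $\rho_\infty^{-2\Delta}\sL^\out$ are covariant, with one marked point of weight $\Delta$.

\begin{lemma}\label{lem:ward}
A covariant measure with weights $\Ds,\Delta'$ at $1,\infty$ and with $m(\rho^s)<\infty$ for $s>0$ is a Ward measure. Moreover, for $\bullet\in\{\inn,\out\}$ and $F$ of weight $(\Delta_j,\Delta_j)$,
\begin{equation}\label{eq:pi}
\pi_j(F)=\sL^{\bullet,\#}[\rho_\infty^{-2\Delta_j}F]/R^\bullet(\Delta_j).
\end{equation}
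\end{lemma}
\begin{proof}
Apply \eqref{eq:cov} to the flow of $-z^{1-k}\partial_z$ outside a small disk, for small complex times. Test it against $\chi(\log\rho)F$, where $\chi$ is smooth and vanishes near $-\infty$. The first variation of the loop term is the Schwarzian term of $L_{-k}$ \cite{BJ,GQW}. The flow is tangent to the identity at $\infty$. So only the motion of the point $1$ contributes, and by scaling it gives the factor $h+k\Ds-\Delta'$, plus a term in $\chi'$. The moment bound lets us translate $\chi$ so that it tends to $1$. This proves the first claim.

With a single marked point at $\infty$, the same computation gives $\sL^\bullet[\rho_\infty^{-2\Delta_j}L_{-k}(\chi F)]=0$ for compactly supported $\chi$. If $L_{-k}F$ has weight $(\Delta_j,\Delta_j)$, the integrand depends on the scale only through $\chi$ and $\chi'$. Since $\int\chi'=0$, we get $\sL^{\bullet,\#}[\rho_\infty^{-2\Delta_j}L_{-k}F]=0$. The same holds for $\bar L_{-k}$, and \eqref{eq:pi} follows.
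\end{proof}

\subsection{The expansion}

Let $\psi(D;z_1,z_2)\ge0$ be conformally covariant with weight $\Ds$ at both points. Thus
\[
\psi(D;0,f(w))=|f'(0)f'(w)|^{-2\Ds}\psi_0(|w|)
\]
for some measurable $\psi_0\ge0$. Define
\begin{equation}\label{eq:psihat}
\hat\psi(\Delta_j)=\sL^\bullet[\rho_\infty^{-2\Delta_j}\psi(D;0,1)]/R^\bullet(\Delta_j).
\end{equation}
The proof below shows that this does not depend on $\bullet$.

If $1\notin D$, then $\fq(z)$ extends to a holomorphic map $\fq_D:D\to\D$, because $D$ is simply connected. Given a Ward measure $m$, let $\sM$ be the image of
\begin{equation}\label{eq:glue}
m(dD)\,1_{\{z\in D\}}\,\psi(D;0,z)\,|z(1-z)|^{-4/3}d^2z
\end{equation}
under $(D,z)\mapsto\fq_D(z)$. Let $H'_{j,a}$ be defined by \eqref{eq:H}, using the block whose weight at $\infty$ is $\Delta'$.

\begin{proposition}\label{prop:boot}
Suppose that $\hat\psi(\Delta_j)<\infty$ for all $j$. Then
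\begin{equation}\label{eq:boot}
\int\fq^a\bar\fq^{a'}d\sM=2\pi\sum_{j\ge0}m(\rho^{-2\Delta_j})\,\hat\psi(\Delta_j)\,H'_{j,a}H'_{j,a'}
\end{equation}
holds in $[0,\infty]$ when $a=a'$. If $\sM$ is finite, it holds for all $a,a'$ and the series converges absolutely.
\end{proposition}
\begin{proof}
For a power series $u$, define functions $p_N[u]$ of $D$ by
\[
f'(0)^{-\Ds}f'(w)^{1-\Ds}f(w)^{-2/3}u(f(w))=\sum_{N\ge0}p_N[u]\,w^{N-2/3}.
\]
Then $p_N[z^i]$ is $\rho^{-\Delta_i}$ times a homogeneous polynomial of degree $N-i$ in the $a_k$, and it vanishes for $i>N$. Let $u_a=(1-z)^{-2/3}\fq(z)^a$ and $\psi^{(N)}=2\pi\int_0^1\psi_0(r)r^{2N-1/3}dr$. Substituting $z=f(w)$ and applying Parseval's identity on circles, we get
\begin{equation}\label{eq:pars}
\int\fq^a\bar\fq^{a'}d\sM=\sum_{N\ge0}\psi^{(N)}\,m\big(p_N[u_a]\,\overline{p_N[u_{a'}]}\big).
\end{equation}
For $a=a'$ this follows from Tonelli's theorem. For $a\ne a'$ it then follows from the Cauchy--Schwarz inequality, if $\sM$ is finite.

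The function $F^N_{i,i'}=p_N[z^i]\,\overline{p_N[z^{i'}]}$ has weight $(\Delta_i,\Delta_{i'})$. Varying $f$ by $-f^{k+1}$ gives, for $k\ge1$,
\[
L_kF^N_{i,i'}=-\big(i+\tfrac13-\Ds+k(1-\Ds)\big)F^N_{i+k,i'}=(\Delta_{i+k}+k\Ds-\Ds)F^N_{i+k,i'} ,
\]
and similarly for $\bar L_k$. These are the relations that define the level $l$ vectors $v_l$ of the operator product of two fields of weight $\Ds$. Explicitly, in the Verma module of weight $\Delta_j$ the vector $v_0$ is primary and $L_kv_l=(\Delta_j+l-k+k\Ds-\Ds)v_{l-k}$. By \eqref{eq:irr}, the $\cV_j$-component of $F^N_{i,i'}$ is therefore
\[
\beta_{N,j}\;v_{j-i}\otimes\bar v_{j-i'},\qquad\text{where }\beta_{N,j}=\pi_j(F^N_{j,j}).
\]
By the Ward identities and the definition of the block, $m(v_l\otimes\bar v_{l'})$ is $m(\rho^{-2\Delta_j})$ times the product of the $l$th and $l'$th block coefficients. Hence
\begin{equation}\label{eq:finite}
m\big(p_N[u_a]\,\overline{p_N[u_{a'}]}\big)=\sum_{j\le N}\beta_{N,j}\,m(\rho^{-2\Delta_j})\,H'_{j,a}H'_{j,a'} .
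\end{equation}

Now $F^N_{j,j}\ge0$, so $\beta_{N,j}\ge0$ by \eqref{eq:pi}. Using Parseval's identity again,
\[
\sum_N\psi^{(N)}\beta_{N,j}=\frac1{R^\bullet(\Delta_j)}\,\sL^{\bullet,\#}\Big[\rho_\infty^{-2\Delta_j}\int_D\psi(D;0,z)\,|z|^{4\Ds-2\Delta_j}\frac{d^2z}{|z|^2}\Big]=2\pi\hat\psi(\Delta_j).
\]
The last equality comes from replacing $D$ by $D/z$. Insert \eqref{eq:finite} into \eqref{eq:pars}. The numbers $H'_{j,a}$ are real, so for $a=a'$ all terms are nonnegative and we may sum over $N$ first. For $a\ne a'$ the double series converges absolutely by Cauchy--Schwarz.
\end{proof}

\section{Cutting a gasket at a pinch}\label{sec:cut}

Sample a loop from $\sL$ and root it according to the harmonic measure of $O$ seen from $\infty$. Explore the CLE in $X$ as in Section~\ref{sec:explore}. A \emph{cut} is an ordered pair $(C,C')$ of pieces born at the same pinch.

For a piece $C$, let $O_C$ be the component containing $\infty$ of the complement of its boundary loop, and put $D_C=\hat\C\setminus\overline{O_C}$. These simply connected domains decrease along each branch. For a cut $(C,C')$, let $D_C^+$ be the increasing limit of the domains of the longest descendant of $C$, as time decreases to that of the cut. Then $D_C^+$ contains the bubbles of $C$ and avoids those of $C'$.

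\begin{lemma}\label{lem:D}
There are conformally invariant probability measures $\sD_D$ on loops in $\overline D$ with the following property. Welding $\mathcal M_2^{\rm f.l.}(t,\ell)$ around $\GQD_{0,1}(\ell)$ and integrating over $\ell$ gives a multiple of $\QD_{0,1}(t)$, decorated by an independent sample from $\sD$. Under $\sL$, the loop has conditional law $\sD_{\hat\C\setminus\overline O}$ given $O$.
\end{lemma}
\begin{proof}
Mark a second typical point on the line boundary of the forested line. We are then welding two forested lines to the two sides of $\GQD_{0,2}$. As shown in \cite[Section 7.1]{ACSW1}, the result is a disk of weight $2$, and the interfaces are independent of the field given the two marked points. The disk and the forest are invariant under re-rooting, so the two points are typical given the decorated surface. Hence the law of the loop does not depend on them. The last claim follows from \cite[Theorem 3.3]{ACSW1}, since the side containing $\infty$ consists of $O$ and a forested line.
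\end{proof}

We also write $\sD_D$ for the law of the inner side of this loop together with a CLE in it. In this section we prove the following two propositions.

\begin{proposition}\label{prop:frame}
Under the counting measure on cuts $(C,C')$, condition on $O$, on $D_C^+$ and on the bubbles of $C'$. Then the bubbles of $C$ and the measure $\mu_C$ are distributed as under $\sD_{D^+_C}$.
\end{proposition}

Fix $\Delta'<\Ds$ close to $\Ds$, and let $\nu'<\frac12$ be its parameter. Define
\begin{equation}\label{eq:m}
m(F)=\sL\Big[\rho_\infty^{-2\Delta'}\sum_{(C,C')}\CR(C',1)^{-2\Ds}\,1_{\{0\in D_C^+\}}\,F(D_C^+)\Big].
\end{equation}
Define $m^\inn$ in the same way, with the bubble of $C$ containing $0$ in place of $D^+_C$. Put
\[
S(\Delta)=m^\inn(\rho^{-2\Delta}).
\]
We will see in Proposition~\ref{prop:const} that $S(\Delta)<\infty$ for $\Delta<\Ds$.

\begin{proposition}\label{prop:mward}
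The measure $m$ is a Ward measure with weight $\Delta'$ at $\infty$, and
\[
m(\rho^{-2\Delta_j})=S(\Delta_j)\,R^\out(\Delta_j)/R^\inn(\Delta_j).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:frame}}

We first treat a version of the exploration that moves in finite steps, and then pass to the limit. Add an independent quantum sphere with a marked point at $\infty$, and fix $\varepsilon>0$.

\medskip\noindent\textbf{Step 1: one step.}
Given a piece with root $x$ and length greater than $\varepsilon$, let $y$ be the boundary point at generalized distance $\varepsilon$ ahead of $x$. Reveal the loops touching the arc $[x,y]$. Between $x$ and $y$ the piece is a Poisson chain of beads. In each bead, the outer arcs of the revealed loops form an $\SLE_{\kappa'}(\kappa'-6)$ \cite{She}.

Apply \cite[Theorem 1.4]{AHSY} with the weights $\gamma^2-2$ and $2-\frac{\gamma^2}2$. It says that this curve exhibits the bead as the welding of two surfaces. One is a sample $N$ from $\mathcal M_2^{\rm f.d.}(2-\frac{\gamma^2}2)$, which borders $[x,y]$. The other is a sample $B$ from $\GQD_{0,2}$, which we call an \emph{upper cell}. Each upper cell is a piece of the exploration, born when the tip reaches the end of its bead. We root it there and repeat the step in every upper cell.

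\medskip\noindent\textbf{Step 2: the form that is preserved.}
We claim that under the counting measure on upper cells $B$ of the $k$th step, the sphere is the welding of a sample from
\begin{equation}\label{eq:form}
\iint\mathsf O_k(t)\times\mathcal M_2^{\rm f.l.}(t,\ell)\times\GQD_{0,1}(\ell)\,dt\,d\ell
\end{equation}
for some measures $\mathsf O_k(t)$. The first factor is $O_B$ with everything in it, the second is $D_B\setminus B$, and the third is $B$ with an independent CLE. For $k=0$ this is the welding of the SLE loop. The root depends only on $O$, so it is uniform on $X$.

Assume \eqref{eq:form}, perform a step, and select a bead. The chains before and after this bead are independent samples from $\GQD_{0,2}$. The boundary of its upper cell $B$ has two arcs, and we claim that the outer side of each is a forested line.

For the arc shared with $N$ this holds by the definition of $N$. The other arc runs between two points of the old forest. Their positions are integrated against generalized length, with a density depending on this arc only through the mass of $B$. By Palm's formula, the generalized disks of the forest containing these points acquire typical marks. Between two typical marks, a generalized disk is a chain with a forested line on each side. So the surfaces attached to the path between our two points, on the side facing $B$, form a forested line given everything else.

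These two lines and $B$ interact with the remaining surfaces only through the quantum lengths $t_1,t_2$ of the lines. Concatenating the lines gives $\mathcal M_2^{\rm f.l.}(t_1+t_2,\ell)$, as required.

The double points on the outer side of $\partial B$ are exactly those of the two forests. Any other one would be visited three times by the loops, and there are no triple points for $\kappa'<8$ \cite{MW}. Hence the remaining surfaces make up $\overline{O_B}$, which proves \eqref{eq:form}.

The curve $\partial D_B$ consists of finitely many $\SLE_\kappa$-type arcs, so it is conformally removable. The embedding of the sphere is therefore a function of $O_B$ and of the undecorated disk $D_B$. By Lemma~\ref{lem:D}, the cell $B$ has law $\sD_{D_B}$ given the field and everything outside $D_B$.

\medskip\noindent\textbf{Step 3: the limit.}
Fix two points $z,z'$. Let $E$ be the event that some cut has $z\in C$ and $z'\in C'$. Let $E_\varepsilon\subset E$ be the event that $z$ and $z'$ lie in different upper cells $B,B'$ produced by the same step.

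On $E$, consider the branch leading to the cut. Its length is bounded below and has finite variation, and the tip advances at a dense set of times. So for small $\varepsilon$ the branch is covered by finitely many steps of uniformly small duration, each with at most one macroscopic jump. A piece fails to end a step in an upper cell only if its whole boundary comes from $[x,y]$ and from loops revealed during that step. This requires two macroscopic jumps. Hence $E_\varepsilon$ holds for all small $\varepsilon$, and $B,B'$ are descendants of $C,C'$ at times tending to that of the cut.

Only small loops are revealed in a short time after the cut. Thus the bubbles of $B,B'$ increase to those of $C,C'$, while $\mu_B\uparrow\mu_C$ and $D_B\uparrow D_C^+$. By Carath\'eodory's theorem the uniformizing maps converge, so the conditional law from Step 2 passes to the limit on $E$. The limiting statement does not involve the field. Letting $z,z'$ range over a countable dense set proves the proposition. \qed

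\subsection{Proof of Proposition~\ref{prop:mward}}

\begin{lemma}\label{lem:mincov}
The measure $m^\inn$ is covariant, with weights $\Ds,\Delta'$ at $1,\infty$.
\end{lemma}
\begin{proof}
Fix $\Phi:V\to\Phi(V)$. For a hull $J\subset V$, put
\[
Z(J)=\exp\big(\tfrac c2\Lambda^*(J,\hat\C\setminus V)-\tfrac c2\Lambda^*(\Phi(J),\hat\C\setminus\Phi(V))\big).
\]
Let $J_t$ be the complement of the component containing $0$, along the radial $\SLE_{\kappa'}(\kappa'-6)$ aimed at $0$. We compare the exploration with the pullback by $\Phi$ of the exploration in $\Phi(V)$. We must show that the density is $Z(J_\tau)$ at the time $\tau$ of the cut, on the event $\{J_\tau\subset V\}$. For the initial loop the density is $Z(J_0)$, by Zhan's theorem. The rule for the root is conformally invariant.

Uniformize the complements of $J_t$ and $\Phi(J_t)$, and let $h_t$ be the map induced by $\Phi$. Let $x_t$ be the driving function and $y_t$ the force point. Set
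\[
M_t=\left|\frac{h_t'(x_t)h_t'(y_t)(x_t-y_t)^2}{(h_t(x_t)-h_t(y_t))^2}\right|^{\frac{6-\kappa'}{2\kappa'}}\frac{Z(J_t)}{Z(J_0)} .
\]
While $x_t\ne y_t$, the curve is a chordal $\SLE_{\kappa'}$ towards $y_t$, and $M_t$ is its restriction martingale \cite{LSW}.

The gap $x_t-y_t$ behaves like a Bessel process of dimension $3-8/\kappa'>1$, so $x_t$ and $y_t$ have absolutely continuous drifts. The first factor of $M_t$ is smooth in $(x_t,y_t)$ and equals $1+O(|x_t-y_t|^2)$. By It\^o's formula, $M$ is therefore a local martingale through the collisions as well, and its Girsanov drift is locally bounded. Weighting by $M$ gives the pullback of $\SLE_{\kappa'}(\kappa'-6)$, up to the exit time from $V$.

Everything else that the exploration reveals is sampled in components already cut off from $0$, according to conformally invariant laws. So $M$ remains a local martingale when this information is added, and $\tau$ is a stopping time for the larger filtration. At time $\tau$ every revealed loop is complete. Thus $x_\tau=y_\tau$ and $M_\tau=Z(J_\tau)/Z(J_0)$. Finally, $O$ and the bubbles of $C'$ lie in $J_\tau$, so the conformal radii in \eqref{eq:m} give the derivative factors in \eqref{eq:cov}.
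\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mward}]
Let $\mathcal AF(D)$ be the $\sD_D$-average of $F$ evaluated at the inner bubble containing $0$, with value $0$ if there is none. Lemma~\ref{lem:D} and Proposition~\ref{prop:frame} give
\[
\sL^\inn[\rho_\infty^{-2\Delta}F]=\sL^\out[\rho_\infty^{-2\Delta}\mathcal AF],\qquad m^\inn(F)=m(\mathcal AF).
\]
By conformal invariance, $\mathcal A$ averages over pre-composition of $f$ with a random self-map of $\D$. So it preserves the weight spaces in $\cV$, and it multiplies each $\rho^s$ with $s>0$ by a positive constant. It also commutes with $L_k,\bar L_k$ for $k\ge0$, which act by post-composition.

Using \eqref{eq:pi} for both values of $\bullet$, we get $\pi_j(\mathcal AF)=k_j\pi_j(F)$, where $k_j=R^\inn(\Delta_j)/R^\out(\Delta_j)$. By \eqref{eq:irr}, $\mathcal A$ acts on $\cV_j$ as the scalar $k_j$. Hence $m=k_j^{-1}m^\inn$ on $\cV_j$. The measure $m^\inn$ is a Ward measure by Lemmas~\ref{lem:mincov} and~\ref{lem:ward}, so both claims follow.
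\end{proof}

\section{The structure constant of a pinch}\label{sec:const}

In this section we compute $T$ and $S$, and we prove the estimates needed to send $\Delta'\uparrow\Ds$.

\begin{proposition}\label{prop:const}
The quantities $T(\Delta)$ and $S(\Delta)$ are finite for $\Delta<\Ds$. For imaginary $P$,
\begin{align}
\frac{4\,T(\Delta)^2}{A^2\,U(\Delta)R^\inn(\Delta)}&=2\pi b\,\frac{\tan(2\pi bP)}P\,\mathcal C(P)^2,\label{eq:T}\\
\lim_{\Delta'\uparrow\Ds}\frac{S(\Delta)}{U(\Delta')}&=\frac{T(\Delta)}{U(\Delta)}\cdot\frac{w_0(P)}{\tan(2\pi bP)} .\label{eq:S}
\end{align}
\end{proposition}

Let $G_{\Delta'}(z)$ be the density of $\sL[\rho_\infty^{-2\Delta'}\mu_X^{\otimes3}]$ at $(0,z,1)$. Let $\psi^0(D;\cdot,\cdot)$ be the density of $\sD_D[\mu^{\otimes2}]$, where $\mu$ is the gasket measure of the inner side. These densities exist by Lemma~\ref{lem:sep}: once a point is alone in its piece, it contributes a factor $\CR^{-2\Ds}$.

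\begin{proposition}\label{prop:limit}
The following hold as $\Delta'\uparrow\Ds$.
\begin{enumerate}
\item[(i)] $G_{\Delta'}/U(\Delta')\to\frac{A^2}2P_{aaaa}$ in $L^1_{\rm loc}(\C\setminus\{0,1\})$.
\item[(ii)] Consider the measure \eqref{eq:glue} built from \eqref{eq:m} and $\psi^0$, divided by $U(\Delta')$. Its mass is bounded, and the law of $r=|f^{-1}(z)|$ is tight in $[0,1)$.
\end{enumerate}
\end{proposition}

\subsection{The Green operator of the length process}

Weight a generalized disk by $e^{-\mathsf m\cdot\mathrm{Area}}$ and by a $\sigma$-mark, and let $Y_t$ be the length of the piece containing the mark. By Sections~\ref{sec:marks} and~\ref{sec:explore}, in a suitable unit of time $Y$ jumps
\[
\text{from $\ell$ to $\ell-y$ at rate }W(y)\frac{K_{1/2}(\ell-y)}{K_{1/2}(\ell)}dy,\qquad
\text{and to $\ell+y$ at rate }\frac n2W(y)\frac{K_{1/2}(\ell+y)}{K_{1/2}(\ell)}dy.
\]
It tends to $0$ at its lifetime. Define
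\[
\cG s(\ell)=K_{1/2}(\ell)\,\E_\ell\int\frac{s(Y_t)}{K_{1/2}(Y_t)}\,dt .
\]
Let $F_1,F_2$ be functionals with weights $f_1,f_2$, at least one of which includes a $\sigma$-mark. By the compensation formula,
\begin{equation}\label{eq:comp}
\sum_{(C,C')}F_1(C)F_2(C')\quad\text{has weight}\quad\mathrm{const}\cdot\cG(f_1*f_2).
\end{equation}
In the same way, the sum over revealed loops of $F_1$(interior)$F_2$(remaining piece) has weight $\mathrm{const}\cdot\cG s$, where $s(\ell)=\int_0^\infty f_1(y)f_2(\ell+y)dy$.

For $x>-1$, set
\[
e_x(\ell)=e^{-x\ell},\qquad \mathsf f_x=e_x*K_{1/2},\qquad \chi_\nu(\cosh s)=\frac{\pi^2}{2\nu}\frac{\sinh(\nu s)}{\sinh(s/2)} .
\]
For $\nu\in(0,1)$, the function $\chi_\nu$ is holomorphic off $(-\infty,-1]$ and positive on $(-1,\infty)$. The next lemma is a continuum version of the solution of the linear loop equation of the $O(n)$ model \cite{BE}.

\begin{lemma}\label{lem:green}
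For $x>-1$ we have $\cG e_x=\mathsf f_x/\chi_\theta(x)$. For $\nu\in(0,\frac12)$,
\begin{equation}\label{eq:pair}
\int_0^\infty K_\nu(\ell)\,\cG e_{\cosh s}(\ell)\,\frac{d\ell}\ell=\frac1{\cos\pi\nu}\cdot\frac{\theta\sinh(\nu s)}{\nu\sinh(\theta s)} .
\end{equation}
\end{lemma}
\begin{proof}
For $\nu\in(0,1)$ and $g$ vanishing on $(-\infty,0)$, define the finite-part integral
\[
\mathcal L_\nu g(\ell)=\mathrm{f.p.}\!\int_0^\infty\frac{K_\nu(y)}y\big[g(\ell-y)-\cos(\pi\nu)\,g(\ell+y)\big]dy .
\]
The finite-part Laplace transform of $K_\nu(y)/y$ at $\cosh s$ is $-\pi\cosh(\nu s)/(\nu\sin\pi\nu)$. So at $\zeta=-\cos\varphi$, the operator $\mathcal L_\nu$ multiplies the two-sided Laplace transform by $-\frac\pi\nu\sin(\nu\varphi)$. The transform of $K_{1/2}$ at this point is $\pi/(2\sin\frac\varphi2)$.

Hence $\mathcal L_\nu K_{1/2}$ and $\mathcal L_\nu\mathsf f_x$ have transforms $-\chi_\nu(-\zeta)$ and $-\chi_\nu(-\zeta)/(\zeta+x)$. In $\{\operatorname{Re}\zeta<1\}$ these have polynomial growth, and the only singularity is the pole at $-x$. Therefore
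\begin{equation}\label{eq:L}
\mathcal L_\nu K_{1/2}=0,\qquad\mathcal L_\nu\mathsf f_x=-\chi_\nu(x)e_x\qquad\text{on }(0,\infty).
\end{equation}

Since $n/2=-\cos\pi\theta$, the generator of $Y$ is $F\mapsto\mathcal L_\theta(FK_{1/2})/K_{1/2}$. Put $F_x=\mathsf f_x/K_{1/2}\ge0$. By \eqref{eq:L},
\[
F_x(Y_t)+\chi_\theta(x)\int_0^t\frac{e_x(Y_u)}{K_{1/2}(Y_u)}du
\]
is a local martingale, so $F_x(Y)$ is a supermartingale. For $-1<x'<\min(x,1)$ we have $F_x=o(F_{x'})$ at infinity. This makes the stopped values of $F_x(Y)$ uniformly integrable. Since $F_x(0+)=0$, the first claim follows.

For $\nu<\frac12$, let $\ell\downarrow0$ in \eqref{eq:L}. We have $\mathsf f_x(\ell)=O(\sqrt\ell)$, so the term with $g(\ell-y)$ is $O(\ell^{1/2-\nu})$. We are left with $\cos(\pi\nu)\int K_\nu\mathsf f_x\,d\ell/\ell=\chi_\nu(x)$, which gives \eqref{eq:pair}.
\end{proof}

Note that $K_{1/2}*K_{1/2}=\frac{\pi^2}2e_1$. By Lemma~\ref{lem:sep} and \eqref{eq:comp}, the weight of two $\sigma$-marks is thus a multiple of $\mathsf f_1\propto\sqrt\ell\,e^{-\ell}$. Also $K_{1/2}*\mathsf f_1\le Ce_{1/2}$, so the weight of three $\sigma$-marks is at most $C\mathsf f_{1/2}$.

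\subsection{Proof of Proposition~\ref{prop:const}}

First let $\nu<\frac12$ be close to $\frac12$. The Laplace transform of $K_{1/2}*K_\nu$ at $x=\cosh s$ is
\[
\frac{\pi^2\sinh(\nu s)}{2\sin(\pi\nu)\sinh(s/2)\,(x+1)} .
\]
Its pole at $-1$ and its jump across $(-\infty,-1)$ give
\begin{equation}\label{eq:mix}
K_{1/2}*K_\nu=\frac{\pi^2}2\Big[e_1-\frac{\cot\pi\nu}\pi\int_0^\infty\frac{\sinh(\nu s)}{\sinh(s/2)}\,e_{\cosh s}\,ds\Big].
\end{equation}

We apply the double counting of Section~\ref{sec:marks} twice. For $T$, put a $\nu$-mark on one side and two $\sigma$-marks on the other. For $S$, put a $\nu'$-mark on one side, and on the other side sum over cuts with a $\nu$-mark in $C$ and a $\sigma$-mark in $C'$. By \eqref{eq:comp}, \eqref{eq:pair} and \eqref{eq:mix}, there is one constant $C_0$ such that
\begin{align}
T(\Delta)\,C^{\rm DOZZ}(\alpha,\alpha_\sigma,\alpha_\sigma)&=C_0\,\frac{c_\nu\,c_{1/2}^2}{\cos\pi\nu},\label{eq:T2}\\
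S(\Delta)\,C^{\rm DOZZ}(\alpha,\alpha_\sigma,\alpha')&=C_0\,\frac{c_\nu\,c_{1/2}\,c_{\nu'}}{\cos\pi\nu'}\Big[1-\frac{\theta\cot\pi\nu}{\pi\nu'}\int_0^\infty\frac{\sinh(\nu s)\sinh(\nu's)}{\sinh(s/2)\sinh(\theta s)}ds\Big].\label{eq:S2}
\end{align}
The Seiberg bounds hold because $\gamma^2>2$.

By Koebe's theorem, the conformal radii raised to the power $-2\Delta$ in $T$ and $S$ are at most $4$. So $T$ and $S$ are finite and holomorphic for $\operatorname{Re}\Delta<\Ds$, and the two identities extend to imaginary $\nu$.

As $\nu'\uparrow\frac12$, the integral in \eqref{eq:S2} tends to $\frac\pi{2\theta}\tan\frac{\pi\nu}{2\theta}$. The bracket therefore tends to
\[
1-\cot(\pi\nu)\tan\frac{\pi\nu}{2\theta}=\frac{w_0(P)}{\tan(2\pi bP)} .
\]
Dividing \eqref{eq:S2} by \eqref{eq:T2} and using \eqref{eq:U} gives \eqref{eq:S}.

Next insert \eqref{eq:cnu} and the DOZZ formula into \eqref{eq:T2}. We use the shift relations
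\[
\Gamma_b(x+b^{\pm1})=\sqrt{2\pi}\,b^{\pm(b^{\pm1}x-1/2)}\,\Gamma_b(x)/\Gamma(b^{\pm1}x).
\]
Up to a factor independent of $P$, they give
\[
T(\Delta)\propto\frac{P\tan(2\pi bP)\,\Gamma_b(2P)\Gamma_b(-2P)}{\prod_{\pm,\pm,\pm}\Gamma_b(\frac Q2\pm P_\sigma\pm P_\sigma\pm P)} ,
\]
which is an instance of the three-point formula of \cite{ACSW2}. The same relations give
\[
\prod_\pm\Gamma_b(b\pm2P)\Gamma_b(b^{-1}\pm2P)\propto P^2\sin(2\pi bP)\sin(2\pi P/b)\,\Gamma_b(2P)^2\Gamma_b(-2P)^2 .
\]
With \eqref{eq:U} and \eqref{eq:R}, this shows that the two sides of \eqref{eq:T} are proportional. At $P=P_*$ we have $\Delta=0$, $T=A$ and $U=1$, and both sides equal $4\pi\theta\tan(\pi(1-\theta))/(1-\theta)$. \qed

\subsection{Proof of Proposition~\ref{prop:limit}}

\noindent\textbf{Proof of (i).}
Consider general points $z_1,\dots,z_4$. Then $G_{\Delta'}$ is the density of $\E\sum_\cK\mu_\cK^{\otimes3}\CR(\hat\C\setminus\cK,z_4)^{-2\Delta'}$. Add a fifth point $z_5$, and explore $\cK$ from its loop around $z_5$. There are three cases:
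\begin{enumerate}
\item $z_4$ is separated from all of $z_1,z_2,z_3$ by pinches;
\item $z_4$ is enclosed by a revealed loop before this happens;
\item $z_4$ lies on the same side of the initial loop as $z_5$.
\end{enumerate}
In the first case, let $C$ be the first piece containing $z_4$ and none of the other points. By \eqref{eq:U},
\[
G_{\Delta'}=U(\Delta')\,G'_{\Delta'}+G''_{\Delta'},
\]
where $G'_{\Delta'}$ uses the factor $\CR(C,z_4)^{-2\Delta'}$ and $G''_{\Delta'}$ collects cases 2 and 3. By Lemma~\ref{lem:sep}, $G'_{\Ds}=\frac{A^2}2P_{aaaa}$. Since $\CR(C,z_4)\le4|z_4-z_1|$, monotone convergence gives $G'_{\Delta'}\to G'_{\Ds}$. The convergence holds in $L^1_{\rm loc}$ by the mass bound in (ii).

It remains to bound $G''_{\Delta'}$ in $L^1_{\rm loc}$. Treat $z_4$ as a $\nu'$-mark and $z_5$ as an area-typical point, whose weight is a multiple of $K_{1-\theta}$. The Liouville five-point function is positive and continuous, so it suffices to bound the mass in (a).

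In case 2, the source at the revealed loop is $\int K_{\nu'}(y)g(\ell+y)dy$, where $g$ is the weight of one, two or three $\sigma$-marks. For $g=K_{1/2}$ this is a bounded multiple of
\[
\int_0^\infty\frac{\sinh(\nu's)}{\sinh(s/2)}\,e_{\cosh s}\,ds\le\int_0^\infty e_{\cosh s}\,ds .
\]
Applying $\cG$ gives at most $\mathsf f_1\int_0^\infty ds/\chi_\theta(\cosh s)$, which is finite because $\theta>\frac12$. For the other choices of $g$ the source is at most $Ce_{1/4}$. Each earlier pinch applies a convolution and $\cG$. So the final weight is at most $C\mathsf f_{1/8}$, uniformly in $\nu'$, and its integral against $K_{1-\theta}\,d\ell/\ell$ is finite.

In case 3, differentiating in $\mathsf m$ shows that the side containing $z_4,z_5$ has weight at most $C\ell K_{1-\nu'}(\ell)$. The other side has weight at most $C\mathsf f_{1/2}$. The mass is again bounded.

\medskip\noindent\textbf{Proof of (ii).}
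By Proposition~\ref{prop:frame}, the measure \eqref{eq:glue} describes cuts with two gasket points $0,z$ in $C$ and one gasket point $1$ in $C'$.

Consider the Liouville four-point function with charges $\alpha_\sigma,\alpha_\sigma,\alpha_\sigma,\alpha'$ at $0,z,1,\infty$. By the fusion estimate \cite{BW}, it is $|z|^{-e+o(1)}$ as $z\to0$, where
\[
e=\alpha_\sigma^2-\tfrac12(2\alpha_\sigma-Q)^2=1+\tfrac{\gamma^2}8+\tfrac1{\gamma^2}>1.7 .
\]
The analogous estimates hold at $1$ and $\infty$, uniformly for $\alpha'$ near $\alpha_\sigma$. So this function dominates a multiple of $|z(1-z)|^{-4/3}$. By (b), it is enough to prove (ii) for the marked quantum sphere.

By (a) and \eqref{eq:comp}, the mass of the marked sphere is a bounded multiple of
\[
\int K_{\nu'}\,\cG(K_{1/2}*\mathsf f_1)\,\frac{d\ell}\ell .
\]
By \eqref{eq:pair} this is $O(1/\cos\pi\nu')=O(U(\Delta'))$.

Restricting the length of $C$ to lie outside $[1/R,R]$ replaces $\mathsf f_1$ by $\mathsf f_11_{[1/R,R]^c}$. The convolution is then at most $o_R(1)\,e_{1/2}$. So after division by $U(\Delta')$, the length of $C$ is tight in $(0,\infty)$.

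Now replace $C$ by the upper cell $B$ from the proof of Proposition~\ref{prop:frame}. As $\varepsilon\to0$, its length $\ell$ converges to that of $C$. Since $D_B\subset D_C^+$, the replacement can only increase $r$.

Let $t$ be the quantum length of $\partial D_B$. By \eqref{eq:form}, the law of $D_B$ with its two marks given $t$ depends on neither $\Delta'$ nor $\varepsilon$. Under this law $\ell$ has density proportional to $p_t(\ell)\mathsf f_1(\ell)$, where $p_t$ is the density at time $t$ of a subordinator with L\'evy measure proportional to $W(y)dy$. Hence $\ell\to\infty$ in probability as $t\to\infty$. Because $\theta>\frac12$, also $\ell\to0$ in probability as $t\to0$. So $t$ is tight in $(0,\infty)$ as well.

By scaling, the laws of $r$ for different values of $t$ differ only by an exponential tilt in the area. They are therefore tight in $[0,1)$ when $t$ ranges over a compact set. Fatou's lemma as $\varepsilon\to0$ completes the proof. \qed

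\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Uniqueness of $\sM_0$ and $\sM_1$ follows from the Stone--Weierstrass theorem.

\medskip\noindent\textbf{Case I: $P_{aaaa}$.}
By Lemma~\ref{lem:sep}, for three gasket points there is exactly one cut with two of them in $C$ and the third in $C'$. By Proposition~\ref{prop:frame}, the cuts with $0,z\in C$ contribute
\[
g^{\Delta'}(z)=\int m(dD)\,1_{\{z\in D\}}\,\psi^0(D;0,z)
\]
to $G_{\Delta'}(z)$. The other two pairs are reduced to this one by the maps $w\mapsto1-w$ and $w\mapsto w/z$. Thus
\begin{equation}\label{eq:mcshane}
G_{\Delta'}(z)=g^{\Delta'}(z)+g^{\Delta'}(1-z)+|z|^{2\Delta'-6\Ds}g^{\Delta'}(1/z).
\end{equation}

Let $\sM^{\Delta'}$ be the measure of Proposition~\ref{prop:boot} for $(m,\psi^0)$, multiplied by $2/(A^2U(\Delta'))$. By Lemma~\ref{lem:D} and \eqref{eq:psihat}, we have $\hat\psi^0=T/R^\out$. Together with Proposition~\ref{prop:mward}, this gives
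\begin{equation}\label{eq:prelimit}
\int\fq^a\bar\fq^{a'}d\sM^{\Delta'}=\pi\sum_{j\ge0}\frac{4\,T(\Delta_j)}{A^2R^\inn(\Delta_j)}\,\frac{S(\Delta_j)}{U(\Delta')}\,H'_{j,a}H'_{j,a'} .
\end{equation}
By Proposition~\ref{prop:const}, each term converges as $\Delta'\uparrow\Ds$ to the corresponding term of \eqref{eq:main} with $i=0$.

To pass to the limit in the sum, we go back to the series \eqref{eq:pars}, with the same normalization. Each of its terms converges by \eqref{eq:finite}. For the tail over $N>N_0$ we may take $a=a'$, by Cauchy--Schwarz. Split $\psi^{(N)}$ at $r=1-\delta$.
\begin{itemize}
\item The part with $r>1-\delta$ is at most the mass of $\{r>1-\delta\}$, since $|\fq|<1$. This is uniformly small by Proposition~\ref{prop:limit}(ii).
\item On the circle of radius $1-\delta/2$, Koebe's distortion theorem gives
\[
|p_N[u_a]|^2\le C_\delta(1-\delta/2)^{-2N}\rho^{-2\Delta_0}.
\]
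Since $m(\rho^{-2\Delta_0})/U(\Delta')$ is bounded, the part with $r\le1-\delta$ decays geometrically in $N_0$, uniformly in $\Delta'$.
\end{itemize}
So we may take the limit in \eqref{eq:pars}. Rearranging the limiting double series as in Proposition~\ref{prop:boot}, we see that the moments \eqref{eq:prelimit} converge to the right side of \eqref{eq:main}, and that this series converges absolutely.

By the Schwarz lemma $|\fq_D(z)|\le r$, so the measures $\sM^{\Delta'}$ are tight in the open disk. They therefore converge weakly to a finite measure $\sM_0$ on $\D$ with the moments \eqref{eq:main}. Their images under $\lambda$ converge too. Multiply \eqref{eq:mcshane} by $2/(A^2U(\Delta'))$ and apply Proposition~\ref{prop:limit}(i). This shows that $\lambda_*\sM_0$ has a density, and it gives the formula for $P_{aaaa}$.

\medskip\noindent\textbf{Case II: $P_{aabb}$.}
Suppose that $1,\infty\in\cK$ and $0,z\in\cK'$, and that an even number $k\ge2$ of loops separate $\cK$ from $\cK'$. Let $\xi$ be the one adjacent to $\cK$. The next loop lies in a single bubble $D$ of $\xi$, so $D$ contains both $0$ and $z$.

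Let $m_1$ be the law of the bubble containing $0$ under $\sL(d\xi)$, weighted by the two-point gasket density at $(1,\infty)$ of the other side of $\xi$. It is covariant by Zhan's theorem. The inversion $w\mapsto1/w$ gives $m_1(\rho^{-2\Delta})=T(\Delta)$. So $m_1$ is a Ward measure with $\Delta'=\Ds$.

Let $\psi^{k-1}(D;\cdot,\cdot)$ be the two-point density of the gaskets at depth $k-1$ of a CLE in $D$. Then
\[
P_{aabb}(z)=\frac2{A^2}\sum_{k=2,4,\dots}\int m_1(dD)\,1_{\{z\in D\}}\,\psi^{k-1}(D;0,z).
\]
The quantity $\sL^\inn[\rho_\infty^{-2\Delta}\psi^{k-1}(D;0,1)]$ is defined like $T(\Delta)$, except that it uses the $k$th loop between the gasket and $\infty$ instead of the first. By the Markov property and \eqref{eq:U}, it equals $U(\Delta)^{k-1}T(\Delta)$. So \eqref{eq:psihat} with $\bullet=\inn$ gives $\hat\psi^{k-1}=U^{k-1}T/R^\inn$.

We have
\[
\sum_{k=2,4,\dots}U^k=\frac q{4\cos^2(2\pi bP)-q}.
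\]
Hence Proposition~\ref{prop:boot} and \eqref{eq:T} give \eqref{eq:main} for $i=1$ and $a=a'$, as an identity in $[0,\infty]$.

For $P=\mathrm iy$ with $y\to\infty$, we have $|w_1|\asymp e^{-4\pi by}$ and $|w_0|\asymp e^{-2\pi y/b}$. Since $2b^2>1$, it follows that $0\le w_1(P_j)/P_j\le Cw_0(P_j)/P_j$. So the total mass is finite by Case I, and Proposition~\ref{prop:boot} gives the remaining moments. \qed

\end{document}
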